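\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\se}{\mathsf e}
\newcommand{\sg}{\mathsf f}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Rea}{Re}

\title[Non-vanishing over every constant field extension]
{Non-vanishing of almost all cubic and quartic $L$-functions
over every constant field extension}
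\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that almost all $L$-functions in the non-Kummer cubic and
quartic families over $\F_q[T]$ are nonzero at the central point, and
remain so over all extensions of the constant field simultaneously.
In particular, almost all of the associated cubic Jacobians have no
supersingular factor. The proportion known previously, over the
ground field alone, was doubly exponentially small. At any single
point of the critical line we save a power of the genus. These results
are uniform in $q$ and hold for every prime-power order $\ell\ge3$.
In the quartic family in characteristic $3$ and the sextic family in
characteristic $5$ no central value vanishes. For the remaining sextic
families we raise the non-vanishing proportion to $10^{-9}$.
\end{abstract}
\maketitle

\section{Introduction}

It is expected that $L(1/2,\chi)\ne0$ for almost all Dirichlet
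characters $\chi$ of a fixed order over $\F_q[T]$. Examples of
Li~\cite{Li} and of Donepudi and Li~\cite{DL} show that exceptions can
occur. For fixed $q$, the problem has been approached both
analytically and through congruences.

Analytic methods give positive proportions. David, Florea, and Lal\'in
obtained the proportion $0.4718e^{-e^{182}}$ for cubic characters in
the non-Kummer setting~\cite{DFL21}, and positive proportions for
residue symbols of any fixed order in the Kummer setting~\cite{DFL25}.
Hong~\cite[Theorem~1.1]{Hong} treated the non-Kummer families of orders
$3$, $4$ and $6$. His lower bounds lie between $e^{-e^{53}}$ and
$e^{-e^{52}}$, and are the best we know of for these families.

Ellenberg, Li, and Shusterman~\cite{ELS} used torsion of Jacobians to
bound the proportion of vanishing quadratic $L$-functions by a quantity
tending to zero as $q$ grows; see Kim~\cite{Kim} for superelliptic
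curves. Koymans, Pagano, and Shusterman~\cite{KPS} extended the
$2$-adic method of Smith~\cite{Smith} to prove density-one central
non-vanishing for imaginary quadratic characters when
$q\equiv1\pmod8$. Shen~\cite{Shen} proved it for the quadratic
characters of every global function field of odd characteristic.

We consider the families of \cite{Hong}. Let $\ell\ge3$, let
$q\equiv-1\pmod\ell$ be a power of a prime $p$, and put $Q=q^2$. Write
$\sigma$ for the $q$th power map on coefficients. For
$g=(\ell-1)(m-1)$, let $\mathcal C_\ell(g)$ consist of the characters
\begin{equation}\label{eq:family}
 \chi_F=\Bigl(\frac{\cdot}{F}\Bigr)_\ell\Big|_{\F_q[T]},\qquad
 F\in\F_Q[T]\text{ monic, square-free},\quad
 \deg F=m,\quad (F,F^\sigma)=1.
\end{equation}
These characters are even, of conductor $FF^\sigma$, and of order
$\ell$ at every ramified prime. For $\ell=3$ they are all the primitive
cubic characters of genus $g$. We give $\mathcal C_\ell(g)$ the uniform
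probability measure and write $L_q(s,\chi)$ for the Dirichlet
$L$-function.

\subsection{Main results}

Our first theorem replaces the cubic and quartic proportions of
\cite{Hong} by $1$.

\begin{theorem}\label{thm:point}
Let $\ell\ge3$ be a prime power. There is $\delta=\delta(\ell)>0$ such
that
\[
 \Pr\bigl(L_q(\tfrac12+it,\chi)=0\bigr)\ll_\ell m^{-\delta},
\]
uniformly in $q\equiv-1\pmod\ell$, $m\ge2$ and $t\in\mathbb R$.
\end{theorem}

The second theorem excludes a dense set of points at once.

\begin{theorem}\label{thm:all}
Let $\ell\ge3$ be a prime power. Uniformly in $q\equiv-1\pmod\ell$ and
$m\ge2$,
\[
 \Pr\Bigl(L_q\Bigl(\frac12+\frac{2\pi ir}{\log q},\chi\Bigr)=0
 \text{ for some }r\in\Q\Bigr)\ll_\ell(\log m)^{-1/5}.
\]
\end{theorem}

The central value of the base change of $\chi$ to $\F_{q^n}(T)$ is the
product of these values over $r\in\frac1n\Z/\Z$. Thus almost every
$\chi$ has nonzero central value over $\F_{q^n}(T)$ for all $n\ge1$.
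For $\ell=3$ this says that the Jacobian of the associated curve has no
supersingular isogeny factor over $\overline\F_q$.
Theorem~\ref{thm:all} does not follow by summing
Theorem~\ref{thm:point}, since $\gg m$ denominators of $r$ are possible.

The third theorem includes the sextic family.

\begin{theorem}\label{thm:sextic}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $(\ell,p)$ is $(3,2)$, $(4,3)$ or $(6,5)$, then
$L_q(\frac12+2\pi ir/\log q,\chi)\ne0$ for every
$\chi\in\mathcal C_\ell(g)$ and every $r\in\Q$.
\item For $\ell=6$ and every fixed $q\equiv5\pmod6$,
\[
 \liminf_{m\to\infty}\Pr\bigl(L_q(\tfrac12,\chi)\ne0\bigr)>10^{-9}.
\]
\end{enumerate}
\end{theorem}

Every case of \cite[Theorem~1.1]{Hong} is thereby improved. We do not
prove density one for the sextic family when $p\ge11$. Our method needs
a prime modulo which all characters in the family are trivial, and
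there is none for $\ell=6$. The exponent $\delta$ is small, and we do
not obtain a power saving in the size of the family.

\subsection{Method of proof}

Let $\zeta$ be a primitive $\ell$th root of unity and $\lambda=\zeta-1$.
Following Ihara~\cite{Ihara} and Kodani, Morishita, and
Terashima~\cite{KMT}, we regard Frobenius as a braid. The reciprocal
zeros of the $L$-function are then eigenvalues of a Gassner matrix $M$.
We show that the corank of $M-\alpha$ modulo $\lambda^N$ decreases with
probability at least about $1/2$ whenever $N$ increases by $10$.

Varying $N$ prime factors of the conductor to control the $N$th digit is
Smith's idea~\cite{Smith}. Descending by one dimension at a time, and
using repeated Cauchy--Schwarz inequalities to save a power of $m$,
follow \cite{KPS}. In place of their Artin pairings we use a reciprocity
law for affine actions on a plane (Lemma~\ref{lem:recip}), which applies
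to every $\alpha$. For even $\ell$ its leading term can vanish; this is
the difficulty of diagonal pairings met in \cite{KPS,Shen}. We recover
the next digit from the Hermitian symmetry of the Gassner matrix in
several variables (Lemma~\ref{lem:cell}).

This argument applies when $\alpha$ has small order in the residue
field. When that order is large, we vary a single prime and use a
Heisenberg group with a large centre. Together the two cases give
Theorem~\ref{thm:all}.

Section~\ref{sec:prelim} contains the probabilistic and Galois-theoretic
preliminaries, and Section~\ref{sec:gassner} the algebra of the Gassner
matrix. Sections~\ref{sec:small} and~\ref{sec:large} prove
Theorems~\ref{thm:point} and~\ref{thm:all}. Section~\ref{sec:sextic}
proves Theorem~\ref{thm:sextic} independently of the rest.

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:large}, $\ell\ge3$ is a power of
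a prime $\ell_0$, implied constants depend only on $\ell$, and $m$ is
large in terms of $\ell$. Put
\[
 \eta=\frac1{10\log4\ell},\qquad J=\lfloor\eta\log m\rfloor,\qquad
 Y=m^{\eta/1000}.
\]

\subsection{Degrees of the ramified primes}

Write $FF^\sigma=P_1\cdots P_k$ over $\F_q$, with $d_i=\deg P_i$ and
$d_1\le\dots\le d_k$. The $d_i$ are even. Each set of $k$ primes of even
degree and total degree $2m$ arises from exactly $2^k$ characters.

\begin{lemma}\label{lem:degrees}
For some $\delta>0$, the following hold with probability
$1-O(m^{-\delta})$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $k\le2\log m$. At least $J$ of the $d_i$ exceed $m^{1/2}$,
and at most $J/200$ of them are at most $Y^3$.
\item We have $(d_i,d_{i'})\le Y$ for $i\ne i'$, and
$\sum_i(d_i,\ell_0^\infty)\le Y$.
\end{enumerate}
With probability $1-O((\log m)^{-1/5})$ we also have:
\begin{enumerate}[label=\textup{(\alph*)},start=3]
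\item $d_{k-1}>m(\log m)^{-1/4}$, and each $(\Z/d_i)^\times$ has
exponent at most $m(\log m)^{-3/10}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Factoring out $(F,F^\sigma)$ shows that $Q^m(1-q^{-1})$ monic
polynomials of degree $m$ are coprime to their conjugates. Hence
$|\mathcal C_\ell(g)|\ge Q^m(1-q^{-1}-Q^{-1})\ge Q^m/4$. At most
$Q^m/\prod_jj^{c_j}c_j!$ square-free $F$ have $c_j$ prime factors of
degree $j$ for each $j$. At the cost of a factor $4$, we may therefore
take the $d_i/2$ to be the cycle lengths of a uniform permutation of $m$
letters.

For $0\le z_j\le2$, the means $a_m=\E\prod_jz_j^{c_j}$ have generating
function $\exp(\sum z_jx^j/j)$. Thus $ma_m=\sum_jz_ja_{m-j}$, and
\[
 a_m\ll\exp\Bigl(\sum_{j\le m}\frac{z_j-1}j\Bigr).
\]
Markov's inequality gives (a). It gives the first part of (c) on taking
$z_j=1/5$ for $2j>m(\log m)^{-1/4}$ and $z_j=1$ otherwise.

The expected number of $j$-cycles is $1/j$, and that of pairs of
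distinct cycles of lengths $j,j'$ is at most $1/(jj')$. So the first
part of (b) fails with probability $\ll\sum_{b>Y}(\log m)^2/b^2$, and
the sum in (b) has mean $\ll(\log m)^2$. Finally, the exponent of
$(\Z/d)^\times$ is at most $4d\,2^{-\omega(d)}$. The sum of the
exponents in (c) therefore has mean
$\ll\sum_{j\le m}2^{-\omega(j)}\ll m(\log m)^{-1/2}$.
\end{proof}

\subsection{Frobenius as a braid}

Identify $\mathbb C$ with $\overline\Q_{\ell_0}$. We fix $\alpha$ with
$|\alpha|=\sqrt q$ and ask whether it is a reciprocal zero of
$L_q(s,\chi)$, viewed as a polynomial in $q^{-s}$. We may assume that
$\alpha$ is an $\ell_0$-adic unit. Let $\cO$ be the ring of integers of
$\Q_{\ell_0}(\mu_\ell,\alpha)$, with maximal ideal $\fm$. Let $e$ be the
order of the image $\bar\alpha\in(\cO/\fm)^\times$. The field
\[
 \K=\bigcup_{b\ge0}\F_{q^{2e\ell_0^b}}
\]
contains $\mu_{\ell_0^\infty}$, and its absolute Galois group has order
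prime to $\ell_0$.

Let $\mathbf S$ be the set of primes of $\F_q[T]$ of even degree at most
$2m$, listed by increasing degree. A \emph{point} is a prime of $\K[T]$
dividing a member of $\mathbf S$. A prime of degree $d$ has an even
number $n(d)=(d,2e\ell_0^\infty)$ of points. They form a cycle under
$\sigma$, and their degree $d/n(d)$ is prime to $\ell_0$.

For $S\subset\mathbf S$, let $\Pi_S$ be the Galois group of the maximal
pro-$\ell_0$ extension of $\K(T)$ unramified outside $S\cup\{\infty\}$.
It is free, since $H^2(U,\F_{\ell_0})=0$ for an affine curve $U$ over
$\K$. By Kummer theory, any choice of one inertia generator at each
point of $S$ is a basis. Fix an inertia generator
$\gamma_\infty\in\Pi_{\mathbf S}$ at infinity. In the corresponding
decomposition group over $\F_q(T)$, fix a lift $\Phi$ of $\sigma$. Then
$\Phi\gamma_\infty\Phi^{-1}=\gamma_\infty^q$.

Choose a first point $s_P$ of each $P\in\mathbf S$, and list the points
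of $P$ as $s_P,\sigma s_P,\dots$. A \emph{marking} is a system of
inertia generators $\gamma_s\in\Pi_{\mathbf S}$ whose ordered product is
$\gamma_\infty$. Markings exist. Indeed, $\gamma_\infty$ has unit
coordinates in the abelianization, so the product can be made correct
modulo commutators. Conjugating each $\gamma_s$ by an element $h_s$ of
the $b$th term of the lower central series changes the product by
$\prod[h_s,\gamma_s]$ in the next graded piece, and these elements fill
that piece. Successive approximation gives a marking.

The markings form a torsor under the profinite group of automorphisms
that fix $\gamma_\infty$ and conjugate each generator. \emph{We choose
the first points uniformly and independently, and then choose the
marking by Haar measure.} Comparing abelianizations gives
\begin{equation}\label{eq:longitude}
 \Phi\gamma_s\Phi^{-1}=y_s\gamma_{\sigma s}^qy_s^{-1}.
\end{equation}
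We make $y_s$ unique by requiring its exponent sum in
$\gamma_{\sigma s}$ to be zero.

\subsection{Equidistribution}

We use the following form of Chebotarev's theorem, a consequence of
Weil's bound \cite[Proposition~6.4.8]{FJ}. Consider a finite tame Galois
extension of $\F_q(T)$, with geometric group $G$ and at most $D$
geometric branch points, where $D\ge1$. The Frobenius element of a
uniform place above a uniform unramified prime of degree $d$ takes each
value in its coset of $G$ with probability $|G|^{-1}+O(Dq^{-d/2})$.

\begin{lemma}\label{lem:equi}
Let $d\le2m$ be even. Let $S\subset\mathbf S$ have total degree at most
$4m$ and contain no prime of degree $d$. Condition on the first points
of $S$ and on the images in $\Pi_S$ of its generators. Let $G$ be a
finite quotient of $\Pi_S$ to which conjugation by $\Phi$ descends, and
put
\[
 C=\{\Phi^dh\Phi^{-d}h^{-1}:h\in Z(G)\}.
\]
For a uniform prime $P$ of degree $d$, the image of $(y_s)_{s\mid P}$ in
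$G^{n(d)}$ is uniform up to $O(m[G:C]q^{-d/2})$ in total variation. The
same holds in $G^{2n(d)}$ for two independent primes.
\end{lemma}
\begin{proof}
Put $n=n(d)$. The first point of $P$ can be advanced by replacing its
generators $(\gamma_0,\dots,\gamma_{n-1})$ by
$(\gamma_1,\dots,\gamma_{n-1},h^{-1}\gamma_0h)$, where
$h=\gamma_1\cdots\gamma_{n-1}$. This preserves Haar measure and does not
affect $S$. So the first points outside $S$ remain uniform and
independent after conditioning.

The closed subgroup generated by $\gamma_s$ is its own normalizer, so it
determines a place above $s$. For $s$ outside $S$, let $\mathfrak P_s$
be the restriction of this place to the $G$-extension of $\K(T)$, in
which $s$ splits completely. For a point $s'$ of $S$, Artin's pure braid
generator on $s,s'$ conjugates $\gamma_s$ and $\gamma_{s'}$ by their
ordered product, and the intervening generators by a commutator in these
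two elements. It preserves the conditioning and moves only
$\mathfrak P_s$, by $\gamma_{s'}$. Hence the $\mathfrak P_s$ are uniform
and independent.

Number the points of $P$ modulo $n$. Then
$\Phi\mathfrak P_r=y_r\mathfrak P_{r+1}$. Given $\mathfrak P_0$, the
elements $y_0,\dots,y_{n-2}$ are therefore uniform and independent. The
element $\phi=(y_{n-1}^{-1}\Phi)\cdots(y_0^{-1}\Phi)$ fixes
$\mathfrak P_0$, so $\phi^{d/n}$ is the Frobenius element of
$\mathfrak P_0$. The integer $d/n$ is prime to $\ell_0$ and to the order
of $\sigma^n$ on $\K$. Thus $\phi\mapsto\phi^{d/n}$ is a bijection
$G\Phi^n\to G\Phi^d$. The law of Frobenius is invariant under
conjugation by $Z(G)$, hence under multiplication by $C$. It remains to
apply Chebotarev's theorem to $G/C$. For the last assertion, note that
two independent primes coincide with probability $O(dq^{-d})$.
\end{proof}

\subsection{The random character}\label{subsec:random}

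Condition on degrees satisfying (a) and (b), and on the primes $P_i$
with $d_i\le Y^3$. The other degrees are distinct. For each of them
choose $P_i$ uniformly from the set $X_i$ of primes of degree $d_i$,
independently of each other and of the marking. Put $n_i=n(d_i)$, and
label the points of $P_i$ by $\Sigma_i=\{(i,r):0\le r<n_i\}$. Write
$\Sigma_V=\bigcup_{i\in V}\Sigma_i$ and $\Sigma=\bigcup_i\Sigma_i$.

The marking identifies $\Pi_{\{P_1,\dots,P_k\}}$ with the free
pro-$\ell_0$ group $\Pi$ on the $\gamma_s$, $s\in\Sigma$. Call a tuple
$y=(y_s)\in\Pi^\Sigma$ \emph{admissible} if the automorphism
$\Phi_y:\gamma_s\mapsto y_s\gamma_{\sigma s}^qy_s^{-1}$ sends
$\gamma_\infty=\prod\gamma_s$ to $\gamma_\infty^q$. Equation
\eqref{eq:longitude} provides a random admissible tuple. Let $\Pi^{(i)}$
be the quotient of $\Pi$ in which the generators from $\Sigma_i$ are
killed. By construction,
\begin{equation}\label{eq:forget}
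 \text{for $s\notin\Sigma_i$, the image of $y_s$ in $\Pi^{(i)}$
 does not depend on $P_i$.}
\end{equation}

Over $\F_Q(T)$, reciprocity identifies $\chi_F^{\pm1}$ with the Kummer
character of $F/F^\sigma$. Let $\gamma_\infty$ act on $T^{1/\ell}$ by
$\zeta$, and put $\lambda=\zeta-1$ and $\zeta_i=\zeta^{d_i/n_i}$. The
two local characters at $P_i$ take the values $\zeta_i^{\pm1}$ on
$\gamma_{(i,0)}$. We let $\chi$ be the character with
$\chi(\gamma_{(i,r)})=\zeta_i^{(-1)^r}$. Since the first points are
uniform, $\chi$ is uniform among the characters satisfying our
conditioning.

\section{The Gassner matrix}\label{sec:gassner}

\subsection{The matrix and its pairing}

For $V\subset\{1,\dots,k\}$ put
\[
 \Lambda=\cO[t_i:i\in V]/(t_i^\ell-1),\qquad
 \tau_i=t_i-1,\qquad \tau_V=\prod_{i\in V}\tau_i.
\]
Set $t_i=\zeta_i$ for $i\notin V$, and $t_{(i,r)}=t_i^{(-1)^r}$. We also
write $\chi$ for the character $\gamma_s\mapsto t_s$. Note that
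$t_{\sigma s}^q=t_s$ and $\chi(\gamma_\infty)=1$.
\emph{Specialization} means setting $t_i=\zeta_i$ for all $i$.

For $z\in\Lambda[1/\ell]^\Sigma$, let $\gamma_s$ act on a line by
$v\mapsto z_s+t_s(v-z_s)$. Then $h\in\Pi$ acts by
$v\mapsto\chi(h)v+c_z(h)$, where $c_z$ is a cocycle. The Gassner matrix
of an admissible tuple is defined by
\[
 (\bM z)_s=\chi(y_s)z_{\sigma s}+c_z(y_s).
\]
Thus $c_z\circ\Phi_y=c_{\bM z}$. Let $c'_z$ and $\bM'$ be formed with
$t_s^{-1}$ in place of $t_s$. Let $M,M'$ be the specializations; modulo
$\lambda$ they are the permutation matrix of $\sigma$. With
$\gamma_{<s}=\prod_{s'<s}\gamma_{s'}$, put
\begin{equation}\label{eq:pairing}
 \langle z,z'\rangle=\sum_s(1-t_s)z_s
 \bigl(z'_s+\chi(\gamma_{<s})c'_{z'}(\gamma_{<s})\bigr),
\end{equation}
and define $\langle\ ,\ \rangle'$ with $t_s^{-1}$ in place of $t_s$.
After specialization, $\lambda^{-1}\langle\ ,\ \rangle$ is a perfect
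pairing on $\cO^\Sigma$.

\begin{lemma}\label{lem:pairing}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\bM\one=\one$ and
$c_{\bM z}(\gamma_\infty)=qc_z(\gamma_\infty)$.
\item $\langle z,\one\rangle=c_z(\gamma_\infty)$ and
$\langle z,z'\rangle+\langle z',z\rangle'
=c_z(\gamma_\infty)c'_{z'}(\gamma_\infty)$.
\item $\langle\bM z,\bM'z'\rangle$ is the same for all admissible $y$.
It equals $q\langle z,z'\rangle$ if $c_z(\gamma_\infty)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is immediate. For (ii), expand the cocycles over the
generators and use $(1-t)(1-t^{-1})=(1-t)+(1-t^{-1})$. For (iii), let
$\gamma_s$ act on a plane by
\[
 \varrho_{z,z'}(\gamma_s)(u,v)=(u,v)+(t_s-1)(v-z_s)(z'_s,1).
\]
This is a reflection with ratio $t_s$, mirror $v=z_s$ and direction
$(z'_s,1)$. The element $h$ acts on slopes $u/v$ by
$x\mapsto\chi(h)^{-1}x+c'_{z'}(h)$. Hence
$\varrho_{z,z'}\circ\Phi_y=\varrho_{\bM z,\bM'z'}$, and
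$\langle z,z'\rangle$ is the first coordinate of
$\varrho_{z,z'}(\gamma_\infty)(0,0)$. Now use
$\Phi_y(\gamma_\infty)=\gamma_\infty^q$.
\end{proof}

After specialization, $M$ acts on the free $\cO$-module
$H=\{z\in\cO^\Sigma:c_z(\gamma_\infty)=0\}/\cO\one$.

\begin{lemma}\label{lem:zeros}
Suppose that $\alpha$ is a reciprocal zero for $\chi$. Then $\alpha$ is
an eigenvalue of $M$ on $H$, the number $q/\alpha$ is an eigenvalue of
$M'$, and $e\mid d_i$ for some $i$.
\end{lemma}
\begin{proof}
We identify $\chi(P)$ with the value of $\chi$ on geometric Frobenius.
Infinity splits, so $\chi(\Phi)=1$. By Grothendieck's formula, $\alpha$
is an eigenvalue of $c\mapsto c(\Phi\,\cdot\,\Phi^{-1})$ on the classes
in $H^1(\pi_1^{\rm geom},\chi)$ that vanish on inertia. Since
$\alpha^{2e\ell_0^b}\to1$ as $b\to\infty$, an eigenclass is fixed by
$\Gal(\overline\F_q/\K)$, and so descends to $\K$. A cocycle
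representing it defines a homomorphism to a pro-$\ell_0$ group, and
therefore factors through $\Pi$. It equals $c_z$ with
$z_s=c(\gamma_s)/(1-t_s)$, and coboundaries correspond to constant $z$.
This proves the first claim.

An eigenvector $z$ of $M$ with eigenvalue $\alpha\ne q$ has
$c_z(\gamma_\infty)=0$. Hence $\langle z,(\alpha M'-q)z'\rangle=0$ for
all $z'$, which proves the second claim. The third follows by reducing
$M$ modulo $\fm$.
\end{proof}

\subsection{A reciprocity law}

Call a vector $z$ \emph{$V$-integral} if $z_s$ is integral for
$s\in\Sigma_V$ and $\lambda z_s$ is integral for all other $s$. Then
$c_z$ takes values in $\Lambda$, and $\bM z$ is $V$-integral.

Fix $j\in V$ and $V$-integral vectors $z,z'$ with entries in
$\cO[1/\ell]$. We modify the action on the plane by setting
\[
 \tilde\varrho(\gamma_s)(u,v)=\bigl(u^*,\,z_s+t_s(v-z_s)\bigr),\qquad
 u^*=\begin{cases}
 t_su,&s\in\Sigma_j,\\
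 u+(t_s-1)z'_s(v-z_s),&s\in\Sigma_V\setminus\Sigma_j,\\
 u+(t_s-1)z'_sv,&s\notin\Sigma_V.
 \end{cases}
\]
Its coefficients lie in $\Lambda$. At $t_j=1$ it gives a representation
$\varrho_0$ of $\Pi^{(j)}$. For $s\in\Sigma_j$ write
$(U_s,Z_s)=\tilde\varrho(y_s)(0,z_{\sigma s})$. Given a $V$-integral
$Z'\in\Lambda[1/\ell]^\Sigma$, define
\begin{equation}\label{eq:mu}
 \mu(y)=\sum_{s=(j,r)}(-1)^r\,(U_s-Z'_sZ_s)\big|_{t_j=1}.
\end{equation}
This depends on $y$ only through the $\varrho_0(y_s)$, $s\in\Sigma_j$.

\begin{lemma}\label{lem:recip}
Let $y,y^*$ be admissible. Suppose that $y_s$ and $y_s^*$ agree in
$\Pi^{(j)}$ for $s\notin\Sigma_j$, and that $\chi(y_s)=\chi(y_s^*)$ for
$s\notin\Sigma_V$. Suppose also that
$Z'_s\equiv(\bM'(y)z')_s\pmod{(\tau_j,\lambda^2)}$ for
$s\notin\Sigma_j$. Then
\[
 \bigl\langle(\bM(y)-\bM(y^*))z,\,Z'\bigr\rangle
 \equiv\tau_j\bigl(\mu(y)-\mu(y^*)\bigr)\pmod{(\tau_j^2,\lambda^2)}.
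\]
\end{lemma}
\begin{proof}
Put $Z=\bM z$ and $Z^0=\bM'z'|_{t_j=1}$. Let $\Delta$ denote the
difference between the values at $y$ and $y^*$. For $s\notin\Sigma_j$,
the hypotheses give $\Delta Z_s\in\tau_j\Lambda$ and $\Delta Z^0_s=0$.

For $s\in\Sigma_j$, the map $\tilde\varrho(\Phi_y\gamma_s)$ is the
homothety with ratio $t_s$ and centre $(U_s,Z_s)$. For other $s$ it is
the reflection with ratio $t_s$, mirror $v=Z_s$ and direction
$(Z^0_s,1)$, composed with a horizontal translation if
$s\notin\Sigma_V$. That translation depends on $y$ only through the
power of $t_j$ in $\chi(y_s)$, so it is the same for $y^*$. The linear
parts are also the same for $y$ and $y^*$. Let $A_s$ be the linear part
of $\tilde\varrho(\Phi_y\gamma_{<s})$.

For both tuples the product of these maps is
$\tilde\varrho(\gamma_\infty)^q$. Evaluating at the origin and
subtracting gives
\[
 \sum_{s\notin\Sigma_j}(1-t_s)\Delta Z_s\,A_s(Z^0_s,1)
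 +\sum_{s\in\Sigma_j}(1-t_s)A_s(\Delta U_s,\Delta Z_s)=0.
\]
In every term, $A_s$ acts on a vector in $\tau_j\Lambda^2$. Modulo
$(\tau_j,\lambda^2)$, the first row of $A_s$ is
$(1,\chi(\gamma_{<s})c'_{Z'}(\gamma_{<s}))$. Comparing the first
coordinate with \eqref{eq:pairing}, we obtain
\[
 \langle\Delta Z,Z'\rangle
 +\sum_{s\in\Sigma_j}(1-t_s)(\Delta U_s-Z'_s\Delta Z_s)\equiv0
 \pmod{(\tau_j^2,\lambda^2)}.
\]
Finally, $t_{(j,r)}-1\equiv(-1)^r\tau_j\pmod{\tau_j^2}$.
\end{proof}

\section{Eigenvalues of small residual order}\label{sec:small}

We work in the setting of Section~\ref{subsec:random} and assume
$e\le Y$. Then $n=|\Sigma|\le2Y^2$ by (b). We may assume that $\cO$ has
rank at most $n$ over $\Z_{\ell_0}[\zeta]$, since otherwise $\alpha$ is
never an eigenvalue of $M$. Let $W$ be a set of $J$ indices with
$d_i>m^{1/2}$. Our parameters satisfy
\begin{equation}\label{eq:size}
 (4\ell)^J\le m^{1/10},\qquad n^3J^2(2\ell)^J=o(m^{1/5}).
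\end{equation}

\begin{proposition}\label{prop:key}
Let $6\le N\le J-9$, let $M_\circ$ be the matrix of an admissible tuple,
and let $b\in\cO$. If $z,z'\in\cO^\Sigma$ are nonconstant modulo $\fm$,
then
\begin{multline*}
 \Pr\bigl(M\equiv M_\circ\bmod\lambda^{N-1},\
 \langle Mz,M'_\circ z'\rangle\equiv b\bmod\lambda^{N+5}\bigr)\\
 \le\tfrac12\Pr\bigl(M\equiv M_\circ\bmod\lambda^{N-1}\bigr)
 +\exp(-m^{1/3}).
\end{multline*}
\end{proposition}

The proof occupies the next three subsections.

\subsection{A commutator}

Given distinct $j,j'\in V$, define an $\cO$-linear map
$\partial:\Lambda\to\cO/\lambda^2$ on the basis $\prod\tau_i^{a_i}$,
$0\le a_i<\ell$. Its value is $\prod(\zeta_i-1)^{a_i-1}$ if all
$a_i\ge1$ and $a_j=a_{j'}=1$, and zero otherwise. Since
$\lambda^2\mid\ell$, we have
\begin{equation}\label{eq:partial}
 \partial(\tau_j^2\Lambda)=0,\qquad
 \partial(\tau_V\varphi)
 =\varphi\big|_{t_j=t_{j'}=1,\ t_i=\zeta_i\ (i\ne j,j')}
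 \quad(\varphi\in\Lambda).
\end{equation}

\begin{lemma}\label{lem:commutator}
There are a set $V\subset W$ of size $N$ or $N+1$, distinct $j,j'\in V$,
a point $*\in\Sigma_V$, and divisors $a,a'$ of $\lambda$ in $\cO$ with
the following properties. The vectors $\hat z=(z-z_*\one)/a$ and
$\hat z'=(z'-z'_*\one)/a'$ are $V$-integral. Let $\fn$ be the ideal
generated by $1+\zeta$ and their $2\times2$ minors in a basis of the
$V$-integral lattice. Form $\varrho_0$ from $\hat z,\hat z'$. Then there
is $\nu\in\Pi^{(j)}$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item for each $i\in V\setminus\{j\}$, killing the generators from
$\Sigma_i$ kills $\nu$;
\item $\varrho_0(\nu)$ is the translation by $(\vartheta,0)$, where
$\partial(\tau_j\vartheta)\notin\lambda\fn$.
\end{enumerate}
\end{lemma}

The element $1+\zeta$ is a unit for odd $\ell$ and an associate of
$\lambda$ for even $\ell$. In both cases $\lambda^2\in\lambda\fn$.

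\begin{proof}
For $V\subset W$, a \emph{$V$-edge} is a functional $z_s-z_{s'}$ with
$s,s'\in\Sigma_V$, or $\lambda(z_s-z_{s'})$ with $s$ or $s'$ outside
$\Sigma_V$. It \emph{meets} $i\in V$ if $s$ or $s'$ lies in $\Sigma_i$.
For two $V$-edges put
\[
 \fn(\se,\sg)=\bigl(\se(z)\sg(z')-\se(z')\sg(z),\
 (1+\zeta)\se(z)\sg(z')\bigr),
\]
and let $\fn_V\ne0$ be the sum of these ideals. If $V'\subset V$, then
$\lambda^2\fn_V\subset\fn_{V'}\subset\fn_V$.

We first find $V_0$ with $|V_0|\ge J-8$, and $V_0$-edges $\se,\sg$
meeting no common index, such that
$\fn(\se,\sg)\not\subset\lambda\fn_{V_0}$. Start with $V_0=W$. The
vectors $(\se(z),\se(z'))$ span an $\cO$-module which is generated by
those of two edges $\se_1,\se_2$. Remove the at most four indices they
meet, obtaining $V'$. Modulo $\lambda$ times $V_0$-edges, each $V'$-edge
is zero or a $V_0$-edge meeting only $V'$; to see this, move an endpoint
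in $\Sigma_{V_0\setminus V'}$ into $\Sigma_{V'}$. If
$\fn_{V'}\not\subset\lambda\fn_{V_0}$, there are thus two such edges
with $\fn(\sg_1,\sg_2)\not\subset\lambda\fn_{V_0}$. By bilinearity, one
of the pairs $(\se_1,\sg_2)$, $(\se_2,\sg_2)$ is as required. Otherwise
replace $V_0$ by $V'$ and repeat. There are at most two replacements,
since always $\fn_{V'}\supset\lambda^2\fn_W$.

Now let $V\subset V_0$ have size $N$, and contain the indices met by
$\se,\sg$ and two further indices $j,j'$. The \emph{type} of $s$ is $i$
if $s\in\Sigma_i$ with $i\in V$, and $0$ otherwise. Attach to an edge
with endpoints $s,s'$ the element $[\gamma_s,\gamma_{s'}]$ if the types
differ, and the element $\gamma_s\gamma_{s'}^r\in\ker\chi$, for suitable
$r$, if they agree. The values of $c_z$ on these elements are
$(1-t_s)(1-t_{s'})(z_s-z_{s'})$ and $(1-t_s)(z_s-z_{s'})$. Let $h_2$ be
attached to $\sg$. Obtain $h_1$ from the element attached to $\se$ by
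taking successive commutators with one generator of each unused type in
$V\setminus\{j\}$. A commutator with $\gamma_s$ multiplies $c_z$ by
$1-t_s$ and $c'_{z'}$ by $1-t_s^{-1}$.

The element $\nu=[h_1,h_2]$ satisfies (i). In the representation
$\varrho_0$ formed from $z,z'$, it is the horizontal translation by
$c'_{z'}(h_1)c_z(h_2)-c'_{z'}(h_2)c_z(h_1)$. This is
$\tau_{V\setminus\{j\}}$ times an element whose value at the point in
\eqref{eq:partial} is a unit multiple of
\[
 \se(z)\sg(z')-\xi\,\se(z')\sg(z),\qquad \xi\in\pm\mu_\ell.
\]
Adding an index $i\in V_0$ to $V$ multiplies $\xi$ by $-\zeta_i^{\pm1}$.
The values for the two sets generate $\fn(\se,\sg)$. We keep a set $V$
for which the value lies outside $\lambda\fn_{V_0}$, and hence outside
$\lambda\fn_V$.

Finally, let $a$ and $a'$ generate the ideals spanned by the values of
the $V$-edges on $z$ and on $z'$. They divide $\lambda$, and
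$aa'\fn\subset\fn_V$. Passing to $\hat z,\hat z'$ divides the
translation by $aa'$, which proves (ii).
\end{proof}

\subsection{Cells}

Fix the data of Lemma~\ref{lem:commutator}. For the moment fix also the
first points, the marking, and the $P_i$ with $i\notin V$. Let
$x=(P_i)_{i\in V}$ vary. For $i\in V$, let $D_i(x)$ record, for all
$s\notin\Sigma_i$, the value $\chi(y_s)|_{t_i=1}$ and the $s$th row of
$\bM|_{t_i=1}$ modulo $\lambda^{N+4}$. By \eqref{eq:forget}, $D_i$ does
not depend on $x_i$. A \emph{cell} is a level set of $(D_i)_{i\in V}$.
By \eqref{eq:size} there are at most $\exp(m^{1/5})$ cells.

The involution $\iota$ inverting $\zeta$ and the $t_i$ exchanges $\bM$
and $\bM'$. So the corresponding data for $\bM'$ are constant on cells,
as are the values $\chi(y_s)$ for $s\notin\Sigma_V$.

\begin{lemma}\label{lem:cell}
Let $x,x_0$ lie in one cell. Write $\Delta\bM=\bM(x)-\bM(x_0)$ and
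\[
 f(x)=\langle\Delta\bM\hat z,\,\bM'(x_0)\hat z'\rangle.
\]
Then $M(x)\equiv M(x_0)\pmod{\lambda^{N-1}}$ and $f(x)\in\Lambda$. If
the specialization of $f(x)$ is divisible by $\lambda^{N+3}$, then
$\partial f(x)\in\lambda\fn$.
\end{lemma}
\begin{proof}
For $s\in\Sigma_i$, the $s$th row of $\Delta\bM$ vanishes modulo
$\lambda^{N+4}$ when any variable other than $t_i$ is set equal to $1$.
It is therefore divisible by $\tau_{V\setminus\{i\}}$ modulo
$\lambda^{N+4}$, which gives the first claim. The entry
$(\Delta\bM\hat z)_s$ lies in $\Lambda$, because $\chi(y_s)$ is constant
for $s\notin\Sigma_V$. It is likewise divisible by
$\tau_{V\setminus\{i\}}$ modulo $\lambda^{N+3}$. By \eqref{eq:pairing},
\[
 f\equiv\tau_V\varphi\pmod{\lambda^{N+3}}
 \quad\text{for some }\varphi\in\Lambda.
\]
Let $I$ be the ideal generated by $\lambda$, $\tau_j^2$, $\tau_{j'}^2$
and the $\tau_i$ with $i\ne j,j'$. Since $\ell\ge3$, the class
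\[
 \varphi\equiv A+B\tau_j+B'\tau_{j'}+A'\tau_j\tau_{j'}\pmod I
\]
is determined by $f$. By hypothesis and \eqref{eq:partial},
\[
 0\equiv\partial f+(\zeta_j-1)B+(\zeta_{j'}-1)B'\pmod{\lambda^2}.
\]
For odd $\ell$ this finishes the proof, as $\fn=\cO$.

For even $\ell$ we have $\zeta_i-1\equiv\lambda\pmod{\lambda^2}$, and we
must show that $B+B'\in\fn$. The construction is bilinear in arbitrary
$V$-integral vectors $\hat z,\hat z'$, and is defined over
$\Z_2[\zeta]$. It therefore suffices to show that $B+B'$ is an
alternating form modulo $\lambda$. Take $\hat z$ with entries in
$\Q_2(\zeta)$, and take $\hat z'=\iota\hat z$, which is congruent to
$\hat z$ modulo $\lambda$ in the $V$-integral lattice. By
Lemma~\ref{lem:pairing}(iii),
\[
 f+\langle\bM(x_0)\hat z,\Delta\bM'\hat z'\rangle
 +\langle\Delta\bM\hat z,\Delta\bM'\hat z'\rangle=0.
\]
The middle term is $-\iota f$ by Lemma~\ref{lem:pairing}(i),(ii). The
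last term lies in $\tau_VI+\lambda^{N+3}\Lambda$, since $|V|\ge4$. Now
$\iota$ acts trivially modulo $I$, and
$\iota\tau_V=\pm\tau_V\prod_{i\in V}t_i^{-1}$. Hence
\[
 0\equiv(t_jt_{j'}-1)\varphi
 \equiv A(\tau_j+\tau_{j'})+(A+B+B')\tau_j\tau_{j'}\pmod I.
\]
Thus $B+B'\equiv0\pmod\lambda$, as required.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

Choose an additive character $\psi$ of $\cO/\lambda\fn$ with
$\psi(\partial(\tau_j\vartheta))\ne1$. The condition
$M\equiv M_\circ\pmod{\lambda^{N-1}}$ defines a union of cells. Let
$\mathcal B$ be one of them, containing a point $x_0$ of the event
$\mathcal E$ to be estimated. By Lemma~\ref{lem:pairing}(i),(ii),
constant vectors do not contribute to $f$. So $aa'f(x)$ specializes to
\[
 \langle(M(x)-M(x_0))z,M'(x_0)z'\rangle
 \equiv\langle(M(x)-M(x_0))z,M'_\circ z'\rangle\pmod{\lambda^{2N-1}}.
\]
Since $2N-1\ge N+5$, Lemma~\ref{lem:cell} gives $\psi(\partial f(x))=1$
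on $\mathcal E\cap\mathcal B$. Therefore
\begin{equation}\label{eq:half}
 \Pr\nolimits_x(\mathcal E\cap\mathcal B)
 \le\tfrac12\Pr\nolimits_x(\mathcal B)
 +\tfrac12\bigl|\E_x1_{\mathcal B}(x)\psi(\partial f(x))\bigr|.
\end{equation}

Form \eqref{eq:mu} from $\hat z,\hat z'$ and $Z'=\bM'(x_0)\hat z'$, and
put $\Theta(x)=\partial(\tau_j\mu(y(x)))$ for all $x$. By
Lemma~\ref{lem:recip}, $\partial f-\Theta$ takes equal values at points
of $\mathcal B$ that differ only in the $j$th coordinate. Hence
$1_{\mathcal B}\psi(\partial f)=\psi(\Theta)\prod_{i\in V}b_i$, where
$|b_i|\le1$ and $b_i$ does not depend on $x_i$. Applying
Cauchy--Schwarz once in each coordinate gives the box-norm inequality
(see \cite{Gowers})
\begin{equation}\label{eq:box}
 \bigl|\E_x1_{\mathcal B}\psi(\partial f)\bigr|^{2^{|V|}}
 \le\E_{x^0,x^1}\,\psi\Bigl(\sum_{\omega\in\{0,1\}^V}
 (-1)^{|\omega|}\Theta(x^\omega)\Bigr),
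 \qquad x^\omega=(x_i^{\omega_i})_i.
\end{equation}
The right side is nonnegative. It depends on $\mathcal B$ only through
the $Z'_s$ modulo $\lambda^2$, $s\in\Sigma_j$, for which there are at
most $\exp(m^{1/5})$ possibilities. Fix one possibility, and average
over the first points and the marking.

The probability that $x_i^0=x_i^1$ for some $i$ is $O(m^22^{-\sqrt m})$.
Otherwise let $S$ consist of the $x_i^0,x_i^1$ with $i\ne j$ and the
$P_i$ with $i\notin V$, and condition as in Lemma~\ref{lem:equi}. Each
$\omega$ gives a projection $\Pi_S\to\Pi^{(j)}$, and so a
$\Phi$-invariant character $\chi_\omega$ with values in
$\Lambda/(\tau_j,\lambda^2)$. Consider all actions of $\Pi_S$ over this
ring of the form
\[
 (u,v)\mapsto(u+c_1(h)v+c_2(h),\ \chi_\omega(h)v+c_3(h)),
\]
for all $\omega$. Let $G$ be the quotient of $\Pi_S$ by their common
kernel. This set of actions is stable under $\Phi$, so conjugation by
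$\Phi$ descends to $G$. Each $c_r(h)$ is a polynomial of degree at most
two in the $O(n)$ values on generators, and the coefficients of these
polynomials determine $h$ in $G$. Thus $\log|G|\ll n^3(2\ell)^J$.

The alternating sum in \eqref{eq:box} is a function of the image in
$G^{2n_j}$ of the $y_s$ at the points of $x_j^0$ and $x_j^1$. Write
$\nu$ in the generators belonging to the vertex $x^1$. Multiply by $\nu$,
on the left, the element $y_s$ at the first point of $x_j^1$. By
Lemma~\ref{lem:commutator}, only the term $\Theta(x^1)$ changes, and it
changes by $\partial(\tau_j\vartheta)$. So the mean of $\psi$ of the
alternating sum over $G^{2n_j}$ is zero.

By Lemma~\ref{lem:equi}, the average of the right side of
\eqref{eq:box} is at most $\exp(-\sqrt m/4)$. By Jensen's inequality and
\eqref{eq:size}, the average of its $2^{|V|}$th root is at most
$\exp(-m^{2/5}/4)$. Summing \eqref{eq:half} over the cells and over the
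possibilities for $Z'$ proves the proposition.\qed

\subsection{The initial corank}

Let $\kappa_b$ be the number of elementary divisors of $M-\alpha$ on $H$
that are divisible by $\lambda^b$. It is nonincreasing in $b$ and
depends only on $M$ modulo $\lambda^b$. Write $a_{ss'}$ for the exponent
sum of $\gamma_{s'}$ in $y_s$.

\begin{lemma}\label{lem:initial}
We have $\Pr(\kappa_2>J/40)\ll m^{-1}$.
\end{lemma}
\begin{proof}
After specialization, $t_s\equiv1+\epsilon_s\lambda\pmod{\lambda^2}$
with $\epsilon_s\in\Z$ prime to $\ell_0$, and
\[
 (Mz)_s\equiv z_{\sigma s}
 +\lambda\sum_{s'}\epsilon_{s'}a_{ss'}(z_{\sigma s}-z_{s'})
 \pmod{\lambda^2}.
\]
The congruence $Mz\equiv\alpha z\pmod{\lambda^2}$ has at least
$\kappa_2-1$ solutions in $\cO^\Sigma$ that are independent modulo
$\fm$. For any solution, $z_{(i,r)}$ reduces to $\bar\alpha^rw_i$ for
some $w_i\in\cO/\fm$. Sum the congruences at $(i,r)$ with weights
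$\alpha^{-r}$. If $\alpha^{n_i}\not\equiv1\pmod\lambda$, this gives
$w_i=0$. For the remaining indices, division by $\lambda$ gives a square
system $Rw=0$ over $\cO/\fm$, with
\[
 R_{ii'}=-\sum_{r,r'}\bar\alpha^{r'-r}\epsilon_{(i',r')}a_{(i,r)(i',r')}
 \quad(i\ne i'),\qquad R_{ii}=R_i^\circ+\bar\alpha\theta_i.
\]
Here $\theta_i\in\F_{\ell_0}$, and $R_i^\circ$ depends only on the
$a_{ss'}$ with $s,s'\in\Sigma_i$.

Replace the $\theta_i$ by fixed values, in one of at most $\ell_0^k$
ways. Expose the primes in order, together with the marking in
$\Pi_{\{P_1,\dots,P_i\}}$. This exposes the leading principal
submatrices of $R$. At each step the corank rises by at most one. It
rises only if the new row, to the left of the diagonal, lies in the row
space of the previous submatrix. For $d_i>Y^3$, apply
Lemma~\ref{lem:equi} to the maximal elementary abelian quotient, of
order at most $\ell_0^n$. Up to an error $\exp(-Y^2)$, the entries of
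the new row are independent, and each takes any value with probability
at most $1/2$. A rise from a corank of at least $J/100$ thus has
conditional probability at most $2^{1-J/100}$.

By (a), a final corank of at least $J/40-1$ requires $J/100$ such rises.
Its probability is at most
$(2\ell_0)^k2^{(1-J/100)J/100}\ll m^{-1}$.
\end{proof}

\subsection{Non-vanishing at a single point}

\begin{proposition}\label{prop:small}
Conditionally on degrees satisfying \textup{(a)} and \textup{(b)}, a
number $\alpha$ with $e\le Y$ is a reciprocal zero with probability
$O(m^{-\eta/100})$.
\end{proposition}
\begin{proof}
Let $8\le N\le J-9$, and fix a class $M_\circ$ modulo $\lambda^{N-1}$
with $\kappa_{N-6}>0$. We bound the probability that
$\kappa_{N+4}=\kappa_{N-6}$. We may assume that
$\kappa_{N-1}=\kappa_{N-6}$. Then in suitable bases of the source and
target $H$,
\[
 M-\alpha=\begin{pmatrix}B_{11}&B_{12}\\B_{21}&B_{22}\end{pmatrix}
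 \equiv\begin{pmatrix}D&0\\0&0\end{pmatrix}\pmod{\lambda^{N-1}}
\]
throughout the class, with $\lambda^{N-6}D^{-1}$ integral. Since
$B_{21}B_{11}^{-1}B_{12}\equiv0\pmod{\lambda^{N+4}}$, the equality
$\kappa_{N+4}=\kappa_{N-6}$ forces $B_{22}\equiv0\pmod{\lambda^{N+4}}$.

An entry of $B_{22}$ is the value of a primitive functional on $H$ at
$(M-\alpha)z$, with $z$ primitive in $H$. Write the functional as
$\lambda^{-1}\langle\,\cdot\,,M'_\circ z'\rangle$. Then $z$ is
nonconstant modulo $\fm$, and so is $z'$ by
Lemma~\ref{lem:pairing}(ii). Proposition~\ref{prop:key} applies.

Let $E_b$ be the expectation of $2^{\kappa_b}$ restricted to the event
that $\kappa_b>0$ and $\kappa_2\le J/40$. Summing over the at most
$\exp(m^{1/5})$ classes gives
\[
 E_{N+4}\le\tfrac34E_{N-6}+\exp(-m^{1/4}).
\]
Iterate with $N=8,18,28,\dots$. If $\alpha$ is a reciprocal zero, then
every $\kappa_b$ is positive by Lemma~\ref{lem:zeros}. By
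Lemma~\ref{lem:initial}, this has probability
$\ll m^{-1}+2^{J/40}(3/4)^{J/10}\ll\exp(-J/100)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
Take $\alpha=q^{1/2+it}$. By Lemma~\ref{lem:degrees} we may assume (a)
and (b). If $e\le Y$, apply Proposition~\ref{prop:small}. If $e>Y$,
Lemma~\ref{lem:zeros} requires $e$ to divide some $d_i$, which has
probability $\ll(\log m)/Y$.
\end{proof}

\section{Eigenvalues of large residual order}\label{sec:large}

For Theorem~\ref{thm:all} we can no longer discard the degrees divisible
by $e$, since $\alpha$ may depend on the degrees.

\subsection{A Heisenberg group}

\begin{proposition}\label{prop:large}
Conditionally on degrees satisfying \textup{(a)--(c)}, a number $\alpha$
with $e>Y$ is a reciprocal zero with probability $O(1/Y)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:zeros} and (b), we may assume that $e\mid d_i$ for
exactly one $i$. Choose $j\in\{k-1,k\}$ different from $i$, and take
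$V=\{j\}$. Fix all the primes except $P_j$, and condition as in
Lemma~\ref{lem:equi}. The field $\Bbbk=\F_{\ell_0}(\bar\alpha)$ has
degree equal to the order of $\ell_0$ modulo $e$. So
$\log|\Bbbk|=o(d_j)$ by (c).

Put $\epsilon=d_i/n_i$. Let $\Pi^{(j)}$ act on $\Bbbk^2$ by
\begin{equation}\label{eq:heis}
 \bar\varrho(\gamma_{(i,r)})(u,v)
 =\bigl(u+\epsilon\bar\alpha^{-r}v,\ v-\epsilon(-\bar\alpha)^r\bigr),
\end{equation}
with the other generators acting trivially. Let $A$ be the
abelianization of $\Pi^{(j)}$ modulo $\ell$. Let $G$ be the image of
$\Pi^{(j)}$ under the product of $\bar\varrho$ and the map to $A$.

Conjugation by $\Phi$ multiplies the two coefficients in
\eqref{eq:heis} by $q/\bar\alpha$ and $\bar\alpha$. So it changes
$\bar\varrho$ by a diagonal conjugation and by a homomorphism to the
horizontal translations, which factors through $A$. Hence it descends to
$G$. The kernel $G_0$ of $G\to A$ is a group of horizontal translations.
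For even $r$, the commutator of $\gamma_{(i,r)}$ and $\gamma_{(i,0)}$
translates by $\pm\epsilon^2(\bar\alpha^r-\bar\alpha^{-r})$. Thus
$e/4\le|G_0|\le|\Bbbk|$.

We have $[G:Z(G)]\le|\Bbbk|^2$, and $[Z(G):C]$ is the number of fixed
points of $\Phi^{d_j}$ on $Z(G)$. This automorphism permutes the basis
of $A$ with at most $kY$ orbits, by (b). Therefore
\[
 [G:C]\le|\Bbbk|^3\ell^{kY}=\exp(o(d_j)).
\]
By Lemma~\ref{lem:equi}, $(y_s)_{s\in\Sigma_j}$ is uniform in $G^{n_j}$
up to $O(1/m)$. Let $G_0$ act on $G^{n_j}$ through the first coordinate.
It suffices to show that each orbit contains at most one tuple for which
$\alpha$ can be a reciprocal zero.

Suppose that $y,y^*$ are two such outcomes, whose images differ by
$\nu\in G_0$. Modulo triple commutators, admissibility says that
$a_{s,\sigma s'}-a_{s',\sigma s}$ is independent of the tuple. The
$y_s$ and $y_s^*$ with $s\in\Sigma_j$ agree in $A$. It follows that
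$\chi(y_s)=\chi(y_s^*)$ for $s\notin\Sigma_j$.

Take primitive vectors with $M(y)z=\alpha z$ and
$M'(y^*)z'=(q/\alpha)z'$. Both are divisible by $\lambda$ outside
$\Sigma_i$, and we normalize them by $z_{(i,0)}=z'_{(i,0)}=1$. Then
$z/\lambda$ and $z'/\lambda$ are $V$-integral, and their representation
$\varrho_0$ reduces to \eqref{eq:heis}. Apply Lemma~\ref{lem:recip} to
them, with $Z'=\bM'(y^*)z'/\lambda$, and specialize. By
Lemma~\ref{lem:pairing}(iii), the left side becomes
\[
 \lambda^{-2}\bigl(\langle M(y)z,M'(y^*)z'\rangle
 -\langle M(y^*)z,M'(y^*)z'\rangle\bigr)
 =\lambda^{-2}(q-q)\langle z,z'\rangle=0.
\]
Thus $\mu(y)\equiv\mu(y^*)\pmod\lambda$. But modulo $\fm$ the difference
$\mu(y)-\mu(y^*)$ is the translation length of $\nu$. Hence $\nu=1$.
\end{proof}

\subsection{Non-vanishing over every constant field extension}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By Lemma~\ref{lem:degrees} we may condition on degrees satisfying
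(a)--(c). Suppose that $\alpha=\xi\sqrt q$ is a reciprocal zero, where
$\xi$ is a root of unity of order $b$. Then so are its conjugates over
$\Q(\mu_\ell,\sqrt q)$. The primitive $b$th roots of unity form $O(1)$
conjugacy classes over this field, all of the same size. Hence their
number is $O(m)$, and the $\ell_0$-part of $b$ has $O(\log m)$ possible
values. By Lemma~\ref{lem:zeros}, $\bar\xi^{2d_i}=1$ for some $i$. So
the part of $b$ prime to $\ell_0$ divides some $2d_i$.

By the divisor bound, it suffices to test $m^{o(1)}$ numbers $\alpha$,
which are determined by the degrees. By
Propositions~\ref{prop:small} and~\ref{prop:large}, each is a reciprocal
zero with conditional probability $O(1/Y)$.
\end{proof}

\section{Sextic case}\label{sec:sextic}

\subsection{The characteristic $p=\ell-1$}

We use a Cartier operator calculation of a standard kind; compare
\cite{Bouw,Elkin}.

\begin{proof}[Proof of Theorem~\ref{thm:sextic}\textup{(i)}]
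Over $\overline\F_q$, the curve attached to $\chi_F$ is
$w^\ell=F/F^\sigma$. The only faithful characters of its covering group
are $\chi^{\pm1}$. The regular differentials in their eigenspaces are
\[
 w\,\frac{h\,dT}F\quad\text{and}\quad w^{-1}\frac{h\,dT}{F^\sigma},
 \qquad h\in\overline\F_q[T],\quad\deg h\le m-2.
\]
As $\ell=p+1$, we have $w^{-1}h\,dT/F^\sigma=w^ph\,dT/F$. Write
$h/F=\sum a_\theta/(T-\theta)$. The Cartier operator sends this
differential to $w\sum a_\theta^{1/p}dT/(T-\theta)$, which is nonzero if
$h\ne0$. By symmetry it is also injective on the other eigenspace.

The factor of the Jacobian belonging to $\chi^{\pm1}$ is therefore
ordinary. Its Frobenius eigenvalues have $p$-adic slopes $0$ and $1$,
whereas $\sqrt q$ times a root of unity has slope $1/2$.
\end{proof}

\subsection{The mollified first moment}

From now on $\ell=6$ and $q$ is fixed, and $e$ is the base of natural
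logarithms. Put $|h|=q^{\deg h}$. Let $\rho(h)=\prod_{P\mid h}\rho_P$,
where $\rho_P=(1+2/|P|)^{-1}$ for even $\deg P$ and $\rho_P=1$
otherwise. Let $\rho_6(h)=\rho(h)$ if $h$ is a sixth power, and
$\rho_6(h)=0$ otherwise. For monic $h$ we have
\begin{align}
 \E\,\chi(h)&=\rho_6(h)
 +O_{q,\varepsilon}(q^{(\varepsilon-1)m}|h|^\varepsilon),
 \label{eq:orth}\\
 \E\,\chi(h)L_q(\tfrac12,\chi)&=\sum_{f\text{ monic}}
 \frac{\rho_6(hf)}{\sqrt{|f|}}
 +O_{q,\varepsilon}(q^{(\varepsilon-1/7)m}|h|^{5/14})
 \qquad(\deg h\le m/10).\label{eq:first}
\end{align}
Formula \eqref{eq:first} is \cite[Theorem~1.2]{Hong}. Formula
\eqref{eq:orth} follows from Cauchy's theorem: by
\cite[Sections~5.1--5.2]{Hong}, the function
$(1-Qu)\sum_F\chi_F(h)u^{\deg F}$ is holomorphic and
$O(|h|^\varepsilon)$ on $|u|\le q^{-1-\varepsilon}$, with value
proportional to $\rho_6(h)$ at $u=1/Q$.

We avoid the second moment by using a fractional one, as in
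Heath-Brown~\cite{HB}. Put
$\cL(z)=\sum_f\chi(f)|f|^{-1/2}z^{\deg f}$, which has no zeros in
$|z|<1$. With $B=m/40$, define
\[
 G=\cL^{3/4}=\sum_nG_nz^n,\qquad \cL^{-1/4}=\sum_nb_nz^n,\qquad
 R=\sum_{n<B}(1-n/B)^2b_n.
\]
Then $R^4=\sum_{\deg h\le m/10}b(h)\chi(h)|h|^{-1/2}$. Here
$|b(h)|\le1$, and $b(h)$ tends to the M\"obius function as $m\to\infty$.
By \eqref{eq:first} and dominated convergence,
\[
 \E\,\cL(1)R^4=\sum_f\frac{\rho(f)}{|f|^3}\sum_{h\mid f^6}b(h)
 +O(q^{(\varepsilon-2/35)m})=1+o(1).
\]
H\"older's inequality with exponents $3$ and $3/2$ now gives
\begin{equation}\label{eq:holder}
 \Pr(\cL(1)\ne0)\ge(1+o(1))\,\|G(1)R^3\|_2^{-4}.
\end{equation}

\subsection{A lower bound for the proportion}

\begin{proof}[Proof of Theorem~\ref{thm:sextic}\textup{(ii)}]
Put $r=e^{-1/m}$ and $A=\lfloor0.92m\rfloor$. The polynomial $\cL$ has
$2m-2$ zeros on the unit circle and one at $\sqrt q$. We have
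$|1-rw|\ge\sqrt r\,|1-w|$ for $|w|=1$, and $|1-rw|\ge r|1-w|$ for
$|w|\le1$. Hence $|G(z)|\le e^{3/4}|G(rz)|$ for $|z|=1$. Write
\[
 G(rz)=S(z)+r^A\sum_nr^{|n-A|}G_nz^n,\qquad
 S(z)=\sum_{n<A}(r^n-r^{2A-n})G_nz^n.
\]
The last term of $G(rz)$ is at most $r^A(\mathcal P_r*|G|)(z)$ in
modulus, where $\mathcal P_r$ is the Poisson kernel. Iteration gives
\begin{equation}\label{eq:poisson}
 |G(1)|\le e^{3/4}\sum_{j\ge0}\beta^j(\mathcal P_{r^j}*|S|)(1),\qquad
 \beta=e^{3/4}r^A=e^{-0.17}+o(1).
\end{equation}
Here $\mathcal P_{r^j}$ is the law of $e^{ix/m}$, where $x$ is a Cauchy
variable of scale $j$.

The Dirichlet polynomial $S(z)R^3$ has degree at most $0.995m$ and
coefficients $O(|f|^{-1/2+\varepsilon})$. By \eqref{eq:orth}, its mean
square changes by $o(1)$, uniformly in $z$, if we replace the $\chi(P)$
by independent variables that are uniform on $\mu_6$ with probability
$\rho_P$ and zero otherwise. In this model,
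\[
 S(z)=\frac{r^A}{\pi i}\int_{(2)}G(ze^{-s/m})\frac{e^{sA/m}\,ds}{s^2-1},
 \qquad
 R=\frac1{\pi i}\int_{(2)}\cL(e^{-s/B})^{-1/4}\frac{e^s\,ds}{s^3}.
\]
On $s=2+it$ we have $|s^2-1|\ge3+t^2$. So the first kernel is at most
$e^{0.92}/\sqrt3$ times the Cauchy density of scale $\sqrt3$. The second
has modulus $e^2/(2\pi)$ times the probability density
$2(4+t^2)^{-3/2}$, for which $|t|$ has mean $2$.

For $|z_0|,|z_1|<1$, expanding the Euler product of the model gives
\[
 \E\Bigl|\frac{\cL(z_0)}{\cL(z_1)}\Bigr|^{3/2}
 \le C\exp\Bigl(\frac9{16}\sum_{n\ge1}\frac{|z_0^n-z_1^n|^2}n\Bigr)
 =C\Bigl(\frac{|1-z_0\bar z_1|^2}{(1-|z_0|^2)(1-|z_1|^2)}\Bigr)^{9/16},
\]
where $\log C\ll\sum_P|z_0^{\deg P}-z_1^{\deg P}||P|^{-3/2}$. Thus $C$
is bounded, and tends to $1$ as $z_0-z_1\to0$. For $z_0=e^{-(2+ix)/m}$
and $z_1=e^{-(2+it)/B}$, the last quotient is at most
$(1+o(1))(82+40|t|+|x|)^2/640$. By H\"older's inequality and the
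arithmetic-geometric mean inequality,
\[
 \Bigl\|\cL(z_0)^{3/4}\prod_{i=1}^3\cL(z_i)^{-1/4}\Bigr\|_2
 \le\frac13\sum_{i=1}^3
 \Bigl(\E\Bigl|\frac{\cL(z_0)}{\cL(z_i)}\Bigr|^{3/2}\Bigr)^{1/2}.
\]
Minkowski's inequality in \eqref{eq:poisson} and dominated convergence
now yield
\[
 \limsup_{m\to\infty}\|G(1)R^3\|_2
 \le\frac{e^{3/4}}{1-e^{-0.17}}\cdot\frac{e^{0.92}}{\sqrt3}\cdot
 \Bigl(\frac{e^2}{2\pi}\Bigr)^3\cdot
 \frac{162^{9/16}+\E|x|^{9/16}}{640^{9/32}}.
\]
Here $x$ is Cauchy of scale $j+\sqrt3$, where $j$ is geometric with
ratio $e^{-0.17}$ and hence with mean less than $5.4$. By concavity,
\[
 \E|x|^{9/16}\le\frac{(5.4+\sqrt3)^{9/16}}{\cos(9\pi/32)}<4.8.
\]
The four factors are therefore less than $13.6$, $1.45$, $1.63$ and
$3.7$, and their product is less than $120$. Since $120^{-4}>10^{-9}$,
the theorem follows from \eqref{eq:holder}.
\end{proof}

\end{document}
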